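# A density threshold for Hermite Gabor frames that is independent of the order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Hermite function $h_n$ generates a Gabor frame on every lattice of density at least $60$. The best previously known sufficient densities were $n+1$ for general lattices and, for large $n$, $n^{2/3+\eta}$ for rectangular lattices. The constant $60$ cannot be replaced by $6$. More generally, for a finite linear combination of Hermite functions there is a sufficient density that depends only on the number of terms, and not on their orders. The proof turns a failure of the frame property into an elliptic function with prescribed principal parts, and then counts its zeros $2$-adically.

## 1. Introduction

For $\varphi\in L^2(\mathbb R)$ and a lattice $\Lambda\subset\mathbb R^2$, the Gabor system is
$$\mathcal G(\varphi,\Lambda)=\{e^{2\pi i vx}\varphi(x-u):(u,v)\in\Lambda\}.$$
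It is a *frame* if $\sum_{\psi\in\mathcal G(\varphi,\Lambda)}|\langle f,\psi\rangle|^2\asymp\|f\|_2^2$ on $L^2(\mathbb R)$. The *density* $D$ of $\Lambda$ is the reciprocal of its covolume, so $a\mathbb Z\times b\mathbb Z$ has density $1/(ab)$. We consider the Hermite functions
$$h_n(x)=c_ne^{\pi x^2}\frac{d^n}{dx^n}e^{-2\pi x^2}.$$

### Known results

- Gröchenig and Lyubarskii [GL] proved that $\mathcal G(\varphi,\Lambda)$ is a frame if $D>n+1$ and $0\neq\varphi\in\operatorname{span}(h_0,\dots,h_n)$. Ulanovskii and Zlotnikov [UZ] showed that this is sharp for that class of windows.
- Faulhuber, Shafkulovska and Zlotnikov [FSZ] proved that $\mathcal G(h_n,a\mathbb Z\times b\mathbb Z)$ is a frame if $ab\le n^{-2/3-\eta}$, for any $\eta>0$ and all sufficiently large $n$. They also found frame regions near the coordinate axes.
- Faulhuber and Petersen [FP] determined all rectangular lattices on which $h_1$ generates a frame. Liehr, Shafkulovska and Taylor [LST] did so for all lattices of rational density, and showed that $D=q/p$ with $q\ge np+2$ suffices for $h_n$, $n\ge1$. Here and below $p,q$ are coprime.
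- Extending [FP], Lemvig [L2] proved that $\mathcal G(h_n,a\mathbb Z\times b\mathbb Z)$ is a frame if $ab<1$ is irrational, or if $ab=p/q$ with $q-p>n$.
- Rectangular lattices that fail to give frames are known at the densities $(k+1)/k$, $3$ and $4$ [LN, L1, HLV].

These results leave open whether the density needed for $h_n$ tends to infinity with $n$. They do not provide a single rational density that works for all orders and all lattices.

### New results

**Theorem 1.** *For every $n\ge0$ and every lattice $\Lambda\subset\mathbb R^2$ of density at least $60$, the system $\mathcal G(h_n,\Lambda)$ is a frame for $L^2(\mathbb R)$. In particular, the frame set of every Hermite function contains the region $ab\le 1/60$.*

More generally, the number of Hermite coefficients of the window suffices to control the density.

**Theorem 2.** *Let $\varphi$ be a linear combination, with nonzero coefficients, of $m\ge2$ distinct Hermite functions of arbitrary orders. Then $\mathcal G(\varphi,\Lambda)$ is a frame for every lattice of density at least $36m^2\,64^m$.*

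By [UZ], the threshold in Theorem 2 must grow with $m$. Theorem 1 is optimal up to a factor of ten:

**Proposition 3.** *If $\Lambda$ is hexagonal of density $6$ and $n\equiv5\pmod 6$, then $\mathcal G(h_n,\Lambda)$ is not a frame.*

We do not determine the best constant in Theorem 1, and the proof gives no explicit frame bounds.

### The method

Irrational densities are handled by the Wronskian argument of [FP, L2]. The new work concerns $D=q/p$.

If $\mathcal G(h_n,\Lambda)$ is not a frame, we construct an elliptic function $\Phi$ with at most $p$ poles, each of order $n+1$, and with $q$ zeros that we may place almost freely. Counting zeros gives only $D\le n+1$. We then identify $\mathbb C$ with the $2$-adic field $\mathbb C_2$. We show that, with a bounded number of exceptions per pole, the zeros of $\Phi$ lie $2$-adically close to the poles. Placing the $q$ free zeros far from the poles then bounds $q/p$.

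A model for this phenomenon is the rational function $\sum_{k\ge1}k^nx^k$, $n\geq 1$. It has a pole of order $n+1$ at $1$, but it is congruent to $x/(1-x^2)$ modulo $2$. Hence $n-1$ of its zeros satisfy $|x-1|_2<1$.

Several ingredients are classical. The reduction to theta functions is a form of the Zak transform method, also used in [LST]. Moving a complex identity to a $p$-adic field is familiar from the Skolem–Mahler–Lech theorem. We also use Tate's duality for formal groups [T], a version of Dwork's transfer principle (see [K]), and a zero count for sparse polynomials in the spirit of Lenstra [Le].

## 2. Fock space and irrational densities

Throughout, $\varphi$ is a combination of $m\ge1$ distinct Hermite functions $h_{n_1},\dots,h_{n_m}$ with nonzero coefficients.

The Bargmann transform [G1, §3.4] maps $L^2(\mathbb R)$ unitarily onto the Fock space of entire functions, with inner product $\langle F,H\rangle=\int_{\mathbb C}F\overline He^{-\pi|z|^2}$. It sends $h_n$ to a multiple of $z^n$. So it sends $\varphi$ to a polynomial $Q$ with exponents $n_1,\dots,n_m$.

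Identify $(u,v)$ with $u-iv$. Up to phases, time-frequency shifts become
$$W_\mu F(z)=e^{\pi\bar\mu z-\pi|\mu|^2/2}F(z-\mu),\qquad W_\mu W_\nu=e^{2\pi i\operatorname{Im}(\bar\mu\nu)}W_\nu W_\mu .$$
Let $\mathcal F^\infty$ be the space of entire $F$ with $F(z)e^{-\pi|z|^2/2}$ bounded. Since monomials are orthogonal, every $F\in\mathcal F^\infty$ satisfies
$$\langle F,W_\mu Q\rangle=e^{-\pi|\mu|^2/2}\operatorname*{Res}_{w=0}\,e^{-\pi\bar\mu w}F(\mu+w)A(w)\,dw, \tag{1}$$
where $A(w)=\sum_{i=1}^mA_iw^{-n_i-1}$ with fixed constants $A_i\ne0$.

The adjoint lattice is $\Omega=D\Lambda$, and it has covolume $D$. By duality theory and [G2], the following are equivalent:

1. $\mathcal G(\varphi,\Lambda)$ is a frame.
2. $(W_\mu Q)_{\mu\in\Omega}$ is a Riesz sequence.
3. The space $\mathcal K=\{F\in\mathcal F^\infty:\langle F,W_\lambda Q\rangle=0\text{ for all }\lambda\in\Lambda\}$ is zero.

The next lemma is due to [FP, L2] for rectangular lattices. We give their argument in a form that covers all lattices.

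**Lemma 4.** *If $D>1$ is irrational, then $\mathcal G(\varphi,\Lambda)$ is a frame.*

*Proof.* Suppose $\mathcal K\neq0$. This space is invariant under $W_\lambda$ for $\lambda\in\Lambda$. The operators attached to a basis of $\Lambda$ commute up to the factor $e^{\pm2\pi i/D}$, which is not a root of unity. Taking determinants shows that $\mathcal K$ cannot be finite-dimensional.

Let $n=\deg Q$, and let $H\not\equiv0$ be the Wronskian of $d>n$ independent functions $F_j\in\mathcal K$. The Wronskian of the $W_{-z}F_j$ at $0$ equals $e^{-d\pi|z|^2/2}H(z)$. By Cauchy's estimates, this is bounded in $z$.

By (1), no element of $\mathcal K$ vanishes to order exactly $n$ at a point of $\Lambda$. Choosing a basis of $\operatorname{span}(F_j)$ with distinct vanishing orders at such a point shows that $H$ vanishes there to order at least $d-n$. Jensen's formula gives $(d-n)D\le d$. Letting $d\to\infty$ gives $D\le1$, a contradiction. ∎

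*Proof of Proposition 3.* Let $\sigma,\wp$ be the Weierstrass functions of the hexagonal lattice $\Omega$, which has covolume $6$. By symmetry and Legendre's relation, the quasi-period attached to $\mu\in\Omega$ is $\pi\bar\mu/6$. Hence $W_\mu\sigma^6=\sigma^6$. The space of entire functions fixed by all $W_\mu$, $\mu\in\Omega$, is therefore
$$\sigma^6\cdot\operatorname{span}(1,\wp,\wp',\wp^2,\wp\wp',\wp^3)\subset\mathcal F^\infty .$$
By sixfold symmetry, the Taylor exponents of these six functions are congruent to $0,4,3,2,1,0$ modulo $6$, respectively. So the space is orthogonal to $z^n$. It is invariant under $W_\lambda$ for $\lambda\in\Lambda$, because these operators commute with the $W_\mu$. Hence it is contained in $\mathcal K$. ∎

## 3. Rational density: an elliptic function

Let $D=q/p>1$, and assume that $\mathcal G(\varphi,\Lambda)$ is **not** a frame. Let $\Gamma\subset\Omega$ be any sublattice of index $p$, and put
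$$E=\mathbb C/\Gamma,\qquad C=\Omega/\Gamma\subset E .$$
Write $\zeta,\wp$ for the Weierstrass functions of $\Gamma$.

**Proposition 5.** *There is $z_*\in E$ with the following property. For any distinct $z_1,\dots,z_q\in E\setminus C$ with sum $z_*$, there are a $\Gamma$-periodic function of the form*
$$\mathfrak g(z)=\sum_{j=1}^q\zeta(z-z_j)+\alpha z+\alpha'\bar z+\alpha'' \tag{2}$$
*and a nonconstant elliptic function $\Phi$ on $E$ such that:*

* *$\Phi(z_j)=0$ for all $j$, and $\Phi$ has no poles outside $C$;*
* *at each $c\in C$, for some constant $\xi_c$,*
$$\Phi(c+w)=\xi_cG_c(w)A(w)+O(1). \tag{3}$$

*Here $G_c$ is defined in terms of the elliptic function $R=\partial\mathfrak g/\partial z$ by*
$$G_c(0)=1,\qquad \frac{G_c'(w)}{G_c(w)}=\mathfrak g(c)+\int_0^wR(c+u)\,du. \tag{4}$$

*Proof.* The covolume of $\Gamma$ is the integer $q$. So for a basis $\gamma_1,\gamma_2$ of $\Gamma$, the operators $\widetilde W_{j\gamma_1+k\gamma_2}=W_{\gamma_1}^jW_{\gamma_2}^k$ form a representation of $\Gamma$.

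For a unitary character $\theta$ of $\Gamma$ and a finite combination $H$ of the $W_\mu Q$, put $Z_\theta H=\sum_\gamma\theta(\gamma)\widetilde W_\gamma H$. Then $Z_\theta\widetilde W_\gamma H=\overline{\theta(\gamma)}Z_\theta H$, and Parseval's identity gives
$$\|H\|^2=\int_{\widehat\Gamma}\int_{\mathbb C/\Gamma}|Z_\theta H(z)|^2e^{-\pi|z|^2}.$$
Choose representatives $\mu_c\in\Omega$ for $c\in C$. Suppose the $p$ functions $Z_\theta W_{\mu_c}Q$ were independent for every $\theta$. By compactness, their Gram matrices would be uniformly positive definite. Then $(W_\mu Q)_{\mu\in\Omega}$ would be a Riesz sequence, contrary to assumption. So they are dependent for some $\theta$, which we fix.

Let $\Theta\subset\mathcal F^\infty$ be the space of entire $F$ with $\theta(\gamma)\widetilde W_\gamma F=F$ for all $\gamma\in\Gamma$. Pairing the dependence relation with $F$ over $\mathbb C/\Gamma$ and unfolding, we obtain constants $\kappa_c$, not all zero, such that
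$$\sum_{c\in C}\kappa_c\langle F,W_{\mu_c}Q\rangle=0\qquad(F\in\Theta). \tag{5}$$

The space $\Theta$ consists of the sections of a line bundle of degree $q$ on $E$. By Abel's theorem, there is $z_*$ such that any $q$ points with sum $z_*$ form the zero divisor of some $F_0\in\Theta$. Take $F_0$ with zeros $z_1,\dots,z_q$.

The function $\mathfrak g=F_0'/F_0-\pi\bar z$ is $\Gamma$-periodic. It has the form (2), because $F_0'/F_0-\sum_j\zeta(z-z_j)$ is entire with periodic derivative. The solution of (4) is
$$G_c(w)=e^{-\pi\bar\mu_cw}F_0(\mu_c+w)/F_0(\mu_c).$$

Let $f$ be an elliptic function with at most simple poles at the $z_j$ and no other poles. Then $fF_0\in\Theta$. By (1) and (5),
$$\sum_{c\in C}\xi_c\operatorname*{Res}_{w=0}f(c+w)G_c(w)A(w)\,dw=0, \tag{6}$$
where the constants $\xi_c=\kappa_ce^{-\pi|\mu_c|^2/2}F_0(\mu_c)$ are not all zero.

For $f=1$, equation (6) says that the principal parts in (3) have total residue zero. So there is a nonconstant elliptic function $\Phi$ with exactly these principal parts. Next take $f=\zeta(z-z_j)-\zeta(z-z_1)$. The residue theorem for $f\Phi$, together with (6), gives $\Phi(z_j)=\Phi(z_1)$. Subtract this common value from $\Phi$. ∎

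Properties (2)–(4) are preserved under translation by an element of $C$. They are also preserved under rescaling of the coordinate $z$, if $\mathfrak g$ and the coefficients $A_i$ are rescaled accordingly.

## 4. Passing to the 2-adic numbers

Let $\mathbb C_2$ be the completion of an algebraic closure $\overline{\mathbb Q}_2$ of $\mathbb Q_2$, and let $\mathcal O$ be its ring of integers. The fields $\mathbb C$ and $\mathbb C_2$ are algebraically closed, of characteristic zero, and of the cardinality of the continuum. Hence they are isomorphic.

Fix an isomorphism that sends the $j$-invariant of $\mathbb C/\Omega$ into $\overline{\mathbb Q}_2$. This is automatic if $j$ is algebraic; otherwise send $j$ to a transcendental element of $\mathbb Q_2$. We use the isomorphism to transport numbers, points of elliptic curves, rational functions and formal series.

**From now on $|\cdot|$ is the 2-adic absolute value, with $|2|=1/2$.**

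### 4.1. Standard facts

A power series $f=\sum f_kt^k$ that converges on an open disc about $0$ is called *analytic*. A quotient of two such series is called *meromorphic*. For $r$ less than the radius of the disc, put $|f|_r=\max_k|f_k|r^k$. This norm is ultrametric and multiplicative, and it extends to meromorphic functions. We use the following basic properties (see [R, Ch. 6]).

**(A1)** For meromorphic $f\ne0$, $\log|f|_r$ is a continuous, piecewise linear function of $\log r$. Its right slope is the number of zeros minus the number of poles in $|t|\le r$. If $f$ has no poles, it is analytic and $|f(t)|\le|f|_r$ for $|t|\le r$. Equality holds on $|t|=r$ if that circle contains no zero.

**(A2)** For meromorphic $f$, we have $|f^{(k)}/k!|_r\le r^{-k}|f|_r$.

**(A3)** If $f$ has no pole on $|t|=r$, the sum of the residues of $f\,dt$ in $|t|<r$ has absolute value at most $r|f|_r$.

**(A4)** A nonzero $\psi\in t\mathcal O[[t]]$ maps $\{|t|<r\}$ onto $\{|t|<|\psi|_r\}$ for $r<1$, and $|f\circ\psi|_r=|f|_{|\psi|_r}$.

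All curves isogenous to $\mathbb C/\Omega$, and the isogenies between them, can be defined over $\overline{\mathbb Q}_2$. By semistable reduction, each such curve $E$ has an equation
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6$$
over the integers of a finite extension of $\mathbb Q_2$, with good or multiplicative reduction. Its formal group has height $1$ or $2$. Put $\omega=dx/(2y+a_1x+a_3)$. For the next two facts, see [S1, Chs. IV and VII].

**(E1)** The kernel of reduction $E_1$ is a subgroup of infinite index in $E(\mathbb C_2)$. Its complement is the set of points with $x,y\in\mathcal O$. The parameter $t=-x/y$ identifies $E_1$ with the disc $|t|<1$, and $t^2x$ and $t^3y$ are units of $\mathcal O[[t]]$. Each disc $U_r=\{|t|\le r\}$, $r<1$, is a subgroup. Doubling is given by a series $[2](t)\in 2t+t^2\mathcal O[[t]]$ and is surjective on $E_1$.

**(E2)** The logarithm $w(t)=\int\omega=t+\cdots$ is analytic on $E_1$, and $w'$ is a unit of $\mathcal O[[t]]$. It is a homomorphism to $(\mathbb C_2,+)$. Its kernel is the torsion subgroup $T$ of $E_1$. This group is infinite, and its elements have $2$-power order.

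**(E3)** An isogeny between two such curves acts on their groups $E_1$ by a nonzero series in $t\mathcal O[[t]]$. This follows from the Néron mapping property [S2, Ch. IV].

**(E4)** Every character $T\to\mathbb C_2^\times$ extends to a homomorphism $\chi:E_1\to\mathbb C_2^\times$ given by a series in $1+t\mathcal O[[t]]$. This is Cartier duality for the $2$-divisible group of the formal group [T, §4]. We call such a $\chi$ an *analytic character*.

A prime on a function of $t$ denotes $d/dt$. We write $\partial f=f'/w'=df/\omega$. By (A2), $|\partial f|_r\le|f|_r/r$.

### 4.2. The choice of $\Gamma$

**Lemma 6.** *The sublattice $\Gamma$ can be chosen so that there is a point $\tau\in E_1\setminus C$ of order $2$ for which*
$$T^-:=\{c\in T:|t(c)|<|t(\tau)|\}\subset C .$$

*Proof.* Let $E^*=\mathbb C/p\Omega$, and let $2^e$ be the largest power of $2$ dividing $p$. Among the points of order $2^{e+1}$ in $E_1^*$, choose $\tau^*$ with $|t(\tau^*)|$ minimal. Since discs are subgroups, every torsion point of $E^*_1$ with smaller $|t|$ has order dividing $2^e$.

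Choose a subgroup $\Gamma/p\Omega$ of order $p$ in $E^*[p]=\Omega/p\Omega$ that contains $2\tau^*$. Then $\Gamma$ has index $p$ in $\Omega$. The isogeny $\psi:E^*\to E$ satisfies $\psi^{-1}(C)=E^*[p]$. So $\tau=\psi(\tau^*)$ has order $2$ and is not in $C$.

By (E3) and (A4), each $c\in T^-$ has a preimage with $|t|<|t(\tau^*)|$. This preimage is a torsion point, so it lies in $E^*[p]$. Hence $c\in C$. ∎

Fix this $\Gamma$. The subgroup $C+E_1$ has infinite index and $q\geq 2$. So we can choose distinct points
$$z_1,\dots,z_q\notin C+E_1$$
with sum $z_*$. Let $\Phi$ and $\mathfrak g$ be given by Proposition 5.

Rescale $z$ so that $dz=\omega$. Then $\wp-x$ is constant and $d\wp/dz=2y+a_1x+a_3$.

At a point $c\in T$, the $2$-adic logarithm $w$ is a local parameter. The expansion of a rational function $f$ in this parameter is the transported complex expansion of $f(c+w)$. Indeed, both use the unique formal parameter at $c$ whose differential is $\omega$.

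### 4.3. The choice of a pole

For $X\subset E$, let $\nu(X)$ be the number of poles minus the number of zeros of $\Phi$ in $X$, counted with multiplicity.

**Lemma 7.** *After a translation by an element of $C$,*
$$\nu(U_r)\ge D\cdot\#(C\cap U_r)\qquad\text{for all }0<r<1. \tag{7}$$

*Proof.* Otherwise each $c\in C$ has a disc $X_c=c+U_{r_c}$ with $\nu(X_c)<D\cdot\#(C\cap X_c)$. Any two of these discs are nested or disjoint. Summing over the maximal ones, we find that their union $X$ satisfies $\nu(X)<Dp=q$.

But $X$ contains all poles of $\Phi$ and none of the zeros $z_1,\dots,z_q$. Since $\nu(E)=0$, this gives $\nu(X)\ge q$, a contradiction. ∎

We assume (7) from now on. By (A1), it forces $|\Phi|_r$ to decrease rapidly in $r$. We will show that this is impossible when $D$ is large.

It is convenient to measure radii by the size of $w$. By (E1) and (E2), $w$ is unbounded on $E_1$. So for each $s\in\mathbb R$ there is a unique $r(s)\in(0,1)$ with $|w|_{r(s)}=2^s$. Put
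$$\|f\|_s=|f|_{r(s)},\qquad N(s)=\#(T\cap U_{r(s)}).$$
Note that $r(s)\le2^s$.

The identity $w\circ[2]=2w$ and (A4) give $|[2]|_{r(s)}=r(s-1)$. Since the kernel of doubling has at most four elements, it follows that
$$\|f\circ[2]\|_s=\|f\|_{s-1},\qquad N(s)\le4N(s-1). \tag{8}$$
Applying (A1) to $w$ and to $\Phi$, we obtain for $s<s'$
$$\log_2\frac{r(s')}{r(s)}=\int_s^{s'}\frac{du}{N(u)},\qquad
\log_2\frac{\|\Phi\|_s}{\|\Phi\|_{s'}}\ge D\cdot\#(C\cap U_{r(s)})\int_s^{s'}\frac{du}{N(u)}. \tag{9}$$

Define $s_0$ by $r(s_0)=|t(\tau)|$. A nonzero root of $[2](t)$ has absolute value at least $1/2$. Hence
$$s_0\ge-1. \tag{10}$$

### 4.4. A 2-adic replacement for $\mathfrak g$

The function $R$ has no poles in $E_1$. Let $g$ be the analytic function on $E_1$ with
$$\partial g=R,\qquad g(0)=\mathfrak g(0).$$
The next lemma shows that $g$ agrees with the non-holomorphic function $\mathfrak g$ at all torsion points of $E_1$.

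**Lemma 8.**

*(a) $g(c)=\mathfrak g(c)$ for all $c\in T$. Consequently, at each $c\in C\cap E_1$ the expansion of $g$ in $w$ is $G_c'(w)/G_c(w)$.*

*(b) $\|g\|_{s+1}\le2\max(1,\|g\|_s)$ for all $s$.*

*(c) If $c,c'\in E_1$ have order $2$, then $g(c)-g(c')+q/t(c)-q/t(c')\in\mathcal O$.*

*Proof.* Put $L(u,z)=\dfrac{y(z)-y(u)}{x(z)-x(u)}$. The addition formula for $\zeta$ reads
$$\zeta(z+u)=\zeta(z)+\zeta(u)+L(u,z)+a_1/2. \tag{11}$$
Let $u\notin E_1$. For $z\in E_1$, the functions $x(z+u)$ and $y(z+u)$ take values in $\mathcal O$, so they belong to $\mathcal O[[t]]$. By (E1), as functions of $z$,
$$L(u,z),\ L(z+u,z)\in-1/t+\mathcal O[[t]]. \tag{12}$$
By (2) and (11),
$$\beta(z):=\mathfrak g(2z)-2\mathfrak g(z)+\mathfrak g(0)=\sum_{j=1}^q\bigl(L(z-z_j,z)-L(-z_j,z)\bigr).$$
Thus $\beta$ is a rational function, and by (12) it lies in $\mathcal O[[t]]$. We also have
$$g\circ[2]-2g+g(0)=\beta, \tag{13}$$
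because both sides vanish at $0$, and applying $\partial$ to either side gives $2R\circ[2]-2R$.

So $g$ and $\mathfrak g$ satisfy the same doubling relation on $T$. Induction on the order of $c$ proves $g(c)=\mathfrak g(c)$, and (4) gives the rest of (a). Part (b) follows from (13), (8) and $|g(0)|\le\|g\|_s$.

For (c), formula (11) gives
$$\mathfrak g(z)=\bigl(q\zeta(z)+\alpha z+\alpha'\bar z\bigr)+\sum_jL(-z_j,z)+\text{const}.$$
The function in parentheses is odd and periodic, so it vanishes at points of order $2$. Now apply (a) and (12). ∎

## 5. Two estimates that do not depend on the orders

### 5.1. A differential equation

Let $G\in\mathbb C_2[[t]]$ be the formal solution of $\partial G=gG$ with $G(0)=1$. We show that rapid decay of $\Phi$ forces $G$ to converge on a large disc. The orders enter the estimate only through $|n_i+1|\le1$.

**Lemma 9.** *Let $B\ge1$ be an integer, and suppose that*
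$$\|\Phi\|_{s+1}\le2^{-(B+2)m}\|\Phi\|_s.$$
*Put $r=r(s)$ and $r'=2^{-2^{-B}}r$. Then:*

*(a) $|g|_r\le1/r$.*

*(b) $G$ converges on $|t|<r'$, and $|G(t)|=1$ there.*

*Proof.* Put $M(u)=\max(1/r(u),\|g\|_u)$. By Lemma 8(b), $M(s+1)\le2M(s)$. Consider the operators
$$\mathcal D_i=w(\partial-g)+n_i+1\qquad(1\le i\le m).$$
Since $|n_i+1|\le1\le2^uM(u)$, every meromorphic $f$ satisfies
$$\|\mathcal D_if\|_u\le2^uM(u)\|f\|_u.$$

At $c\in C\cap E_1$, Lemma 8(a) gives $\mathcal D_i(G_cw^{-k})=(n_i+1-k)G_cw^{-k}$. So $\mathcal D_m\cdots\mathcal D_1$ annihilates $G_cA$. By (3), the function $h=\mathcal D_m\cdots\mathcal D_1\Phi$ has no poles in $E_1$. Therefore
$$\|h\|_s\le\|h\|_{s+1}\le\bigl(2^{s+2}M(s)\bigr)^m\|\Phi\|_{s+1}\le\bigl(2^{s-B}M(s)\bigr)^m\|\Phi\|_s .$$
It follows that for some $i$ the function $f=\mathcal D_{i-1}\cdots\mathcal D_1\Phi$ is nonzero and satisfies
$$\|\mathcal D_if\|_s\le2^{s-B}M(s)\|f\|_s.$$
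Put $F=w^{n_i+1}f$. Dividing by $\|wf\|_s$ gives
$$|\partial F/F-g|_r\le2^{-B}M(s).$$
Since $|\partial F/F|_r\le1/r$, we obtain $M(s)\le\max(1/r,M(s)/2)$. Thus $M(s)=1/r$, which proves (a).

For (b) we use Dwork's transfer argument. Put $\tilde g=gw'$, so that $G'=\tilde gG$. We have just shown that
$$\tilde g=F'/F+\varepsilon,\qquad|\varepsilon|_r\le2^{-B}/r.$$
Define analytic functions $g_k$ on $E_1$ by the formal identity
$$\sum_{k\ge0}g_kX^k=\exp\sum_{k\ge1}\frac{\tilde g^{(k-1)}}{k!}X^k .$$
Setting $t=0$ gives $G(X)=\sum_k g_k(0)X^k$. By Taylor's formula,
$$\sum_{k\ge0}g_kX^k=\Bigl(\sum_{k\ge0}\frac{F^{(k)}}{k!\,F}X^k\Bigr)\exp\sum_{k\ge1}\frac{\varepsilon^{(k-1)}}{k!}X^k. \tag{14}$$

Give a series $\sum f_kX^k$ the submultiplicative norm $\sup_k|f_k|_r(r')^k$. By (A2), the first factor in (14) has norm at most $1$.

If $|k|=2^{-j}$, then $k\ge2^j$, and (A2) gives
$$\bigl|\varepsilon^{(k-1)}/k!\bigr|_r\,(r')^k\le2^{\,j-B}(r'/r)^k\le2^{\,j-B-2^{j-B}}\le\tfrac12 .$$
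The last step uses $2^l\ge l+1$ for all integers $l$. Since $|1/l!|\le2^l$ for $l\geq0$, the exponential in (14) also has norm at most $1$.

Hence $|g_k(0)|\le|g_k|_r\le(r')^{-k}$. Since $g_0=1$, this proves (b). ∎

### 5.2. Sparse polynomials

Define
$$P(X)=\operatorname*{Res}_{w=0}e^{Xw}A(w)\,dw=\sum_{i=1}^m\frac{A_i}{n_i!}X^{n_i},$$
and set
$$(\ell,\kappa)=\begin{cases}(1/3,\,1)&\text{if }m=1,\\ (3m-1,\,0)&\text{if }m\ge2.\end{cases}$$

**Lemma 10.** *For all $d,\delta\in\mathbb C_2$ with $\delta\ne0$, and all $j\ge0$,*
$$|P^{(j)}(d)|\,\bigl(2^{1-\ell}|\delta|\bigr)^j\le2^\kappa\sup_{k\in\mathbb Z}|P(d+k\delta)| .$$

*Proof.* If $m=1$, we may take $P=X^n$. Then
$$|P^{(j)}(d)|\,|\delta|^j\le|j!|\max(|d|,|\delta|)^n=|j!|\max(|P(d)|,|P(d+\delta)|).$$
Let $b$ be the binary digit sum of $j$, so that $|j!|=2^{b-j}$. Since $j\ge2^b-1\ge3(b-1)$, we have $|j!|\,2^{2j/3}\le2$. This proves the claim.

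Now let $m\ge2$. We show that $P$ has zeros on at most $3m-2$ of the circles $|X-d|=2^{-l}|\delta|$, $l\in\mathbb Z$.

* A circle of radius greater than $|d|$ is also centred at $0$. By the Newton polygon, at most $m-1$ such circles contain zeros.
* At most two of the radii lie in $(|d|/4,|d|]$.
* If $d\ne0$, the disc $|X-d|\le|d|/4$ contains at most $2m-3$ zeros.

To prove the last assertion, parametrize the disc by $X=d\exp Y$ with $|Y|\le1/4$. Then $P(d\exp Y)=\sum_k u_kY^k/k!$, where $u_k$ is a fixed linear combination of $n_1^k,\dots,n_m^k$. The sequence $u_k$ satisfies a monic recurrence of order $m$ with integer coefficients. So $u=\sup_k|u_k|>0$ is attained at some $k\le m-1$.

At radius $1/4$, that term has size at least $u\,2^{2-2m}$. Every term with $k\ge2m-2$ has size at most $u\,2^{-k-1}$, which is smaller. By (A1), the disc contains at most $2m-3$ zeros.

Thus some $l\in\{0,\dots,3m-2\}$ gives a circle without zeros. The point $d+2^l\delta$ lies on this circle. By (A1),
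$$|P^{(j)}(d)/j!|\,(2^{-l}|\delta|)^j\le|P(d+2^l\delta)|$$
for every $j$. Since $|j!|\le1$ and $l\le\ell-1$, the lemma follows. ∎

### 5.3. Fourier inversion on torsion points

The second estimate says that $\Phi$ cannot decay rapidly on a disc where $G$ converges.

**Lemma 11.** *Let $s_1=s_0+\ell$ and $s_2>s_1$. Suppose that $G$ converges, with $|G|=1$, on $|t|<r(s_2)$. Suppose also that $N(s)\le N_*$ for $s<s_2$. Then*
$$\|\Phi\|_{s_1}\le2^{1+\kappa-\ell}N_*\,\|\Phi\|_{s_2}.$$

*Proof.* For an analytic character $\chi$, put $d_\chi=\chi'(0)$. Then $\partial\chi=d_\chi\chi$, and $d_\chi$ is additive in $\chi$. At $c\in T$, the expansion of $\chi$ is $\chi(c)e^{d_\chi w}$. Also $\|\chi\|_s=1$ for every $s$.

Since $\tau\notin C$, fact (E4) gives an analytic character $\chi_0$ that is trivial on $C\cap T$ and has $\chi_0(\tau)\ne1$. Put $\delta=d_{\chi_0}$. If $\|\delta w\|_{s_0}<1/2$, then $\exp(\delta w)$ would converge on $U_{r(s_0)}$ and equal $\chi_0$ there. This would give $\chi_0(\tau)=1$. Hence $|\delta|\ge2^{-s_0-1}$, that is,
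$$2^{-s_1}\le2^{1-\ell}|\delta|. \tag{15}$$

Take $s\in(s_1,s_2)$ such that no torsion point lies on $|t|=r(s)$. Put $S=T\cap U_{r(s)}$ and $\Psi=\Phi/G$. The functions $\Psi$ and $\Phi$ have the same norms $\|\cdot\|_u$ for $u<s_2$.

At $c\in C\cap S$, Lemma 8(a) shows that $G$ has the expansion $G(c)G_c(w)$. So by (3), at each $c\in S$ we have
$$\Psi=\eta_cA(w)+O(1),$$
with constants $\eta_c$ that vanish for $c\notin C$.

Put $\hat\eta(\chi)=\sum_{c\in S}\eta_c\chi(c)$. Then $\hat\eta(\chi\chi_0^k)=\hat\eta(\chi)$ for all $k\in\mathbb Z$. The residues of $\chi\Psi\,dw$ in $U_{r(s)}$ sum to $\hat\eta(\chi)P(d_\chi)$. By (A3),
$$|\hat\eta(\chi)P(d_\chi)|\le\|\Phi\|_s$$
for every analytic character $\chi$. Apply this to all the characters $\chi\chi_0^k$, and use Lemma 10 and (15). We obtain
$$|\hat\eta(\chi)|\,|P^{(j)}(d_\chi)|\,2^{-js_1}\le2^\kappa\|\Phi\|_s\qquad(j\ge0). \tag{16}$$

Extend each of the $N(s)$ characters of $S$ to an analytic character. Summing over these extensions, define
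$$\widetilde\Psi=\frac1{N(s)}\sum_\chi\hat\eta(\chi)\,\chi^{-1}\sum_{j\ge0}P^{(j)}(d_\chi)\,w^{-j-1}.$$
The inner sum is finite, and it is the principal part of $e^{d_\chi w}A(w)$. So at $c\in S$, Fourier inversion gives
$$\widetilde\Psi=\frac1{N(s)}\sum_\chi\hat\eta(\chi)\chi(c)^{-1}A(w)+O(1)=\eta_cA(w)+O(1).$$
Thus $\Psi-\widetilde\Psi$ has no poles in $U_{r(s)}$.

Since $N(s)$ is a power of $2$, we have $|1/N(s)|=N(s)$. By (16) and (10),
$$\|\widetilde\Psi\|_{s_1}\le N_*2^{-s_1}2^\kappa\|\Phi\|_s\le2^{1+\kappa-\ell}N_*\|\Phi\|_s .$$

Finally, $\|\Psi\|_{s_1}\le\|\widetilde\Psi\|_{s_1}$. Otherwise we would have $\|\Phi\|_u=\|\Psi-\widetilde\Psi\|_u$ for all $u$ near $s_1$. The left side is strictly decreasing by (9), while the right side is nondecreasing by (A1).

Letting $s\to s_2$ completes the proof. ∎

## 6. Proof of Theorems 1 and 2

Assume $D\ge60$ if $m=1$, and $D\ge36m^264^m$ if $m\ge2$. By Lemma 4, we may assume $D=q/p$ in lowest terms. Suppose that $\mathcal G(\varphi,\Lambda)$ is not a frame, so that Sections 3–5 apply. We distinguish two cases according to the group $T^-$ of Lemma 6.

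### Case 1: $T^-\ne\{0\}$

The group $T^-\subset C$ contains a point $c$ of order $2$. So $p$ is even, and hence $q$ is odd. Since $|t(c)|<|t(\tau)|<1$, Lemma 8(c) gives
$$\|g\|_{s_0}\ge|g(c)-g(\tau)|=\frac1{|t(c)|}>\frac1{r(s_0)}.$$

On the other hand, (8) gives $N(s)\le4\cdot\#T^-$ for $s<s_0+1$. By (9),
$$\log_2\frac{\|\Phi\|_{s_0}}{\|\Phi\|_{s_0+1}}\ge\frac D4\ge3m.$$
Lemma 9(a) with $B=1$ now gives $\|g\|_{s_0}\le1/r(s_0)$, a contradiction.

### Case 2: $T^-=\{0\}$

By (8), for every integer $j\ge0$,
$$N(s)\le4^j\qquad\text{for }s<s_0+j.$$

**Suppose $m=1$.** Put
$$s_1=s_0+\tfrac13,\qquad s_2=s_0+\tfrac7{12},\qquad s_3=s_0+\tfrac{17}{24}.$$
By (9),
$$\log_2\frac{\|\Phi\|_{s_3}}{\|\Phi\|_{s_3+1}}\ge60\Bigl(\frac7{24}\cdot\frac14+\frac{17}{24}\cdot\frac1{16}\Bigr)=\frac{225}{32}>7 .$$
So Lemma 9 applies at $s_3$ with $B=5$. Moreover,
$$\log_2\frac{r(s_3)}{r(s_2)}\ge\frac18\cdot\frac14=2^{-5}.$$
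Hence $G$ converges, with $|G|=1$, on $|t|<r(s_2)$. Now (9) and Lemma 11, with $N_*=4$, give
$$\frac{15}4=60\cdot\frac14\cdot\frac14\le\log_2\frac{\|\Phi\|_{s_1}}{\|\Phi\|_{s_2}}\le\frac53+2=\frac{11}3 .$$
This is false, and Theorem 1 follows.

**Suppose $m\ge2$.** Here $\ell=3m-1$, so $4^{\ell+1}=64^m$. Put
$$s_1=s_0+\ell,\qquad s_2=s_1+\tfrac12,\qquad s_3=s_1+1,\qquad B=6m+1.$$
Then $N(s)\le64^m$ for $s<s_3$, and $N(s)\le4\cdot64^m$ for $s<s_3+1$. By (9),
$$\log_2\frac{\|\Phi\|_{s_3}}{\|\Phi\|_{s_3+1}}\ge\frac D{4\cdot64^m}\ge9m^2\ge(B+2)m$$
and
$$\log_2\frac{r(s_3)}{r(s_2)}\ge\frac1{2\cdot64^m}=2^{-B}.$$
By Lemma 9, $G$ converges, with $|G|=1$, on $|t|<r(s_2)$. Now (9) and Lemma 11, with $N_*=64^m$, give
$$18m^2\le\frac D{2\cdot64^m}\le\log_2\frac{\|\Phi\|_{s_1}}{\|\Phi\|_{s_2}}\le1-\ell+6m=3m+2 .$$
This is false, and Theorem 2 follows. ∎
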